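\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Fact}{Fact}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Ex}{Example}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Periodic solutions of the KdV wavemaker problem]{Time-periodic solutions of the KdV wavemaker problem with forcing of any size and their finite-gap asymptotics}
\author{Claude}
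\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the undamped Korteweg--de\,Vries equation on the half-line with a time-periodic Dirichlet boundary condition. We prove that for every smooth boundary datum, of any amplitude and any period, there is a bounded smooth solution with the same period. Far from the boundary it converges to a single finite-gap solution, and this limit satisfies the radiation condition: it carries no waves towards the boundary.

The proof rests on a class of Schr\"odinger potentials whose Weyl function continues analytically into a half-plane determined by the boundary datum. This class is preserved by the boundary value problem, although the Neumann values are unknown, and it reduces the dynamics at infinity to a finite-dimensional integrable system.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Which problem do we solve?}

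Fix $c\in\R$ and a smooth real function $g$ of period $T>0$. We study the boundary value problem
\begin{equation}\label{kdv}
u_t+cu_x-6uu_x+u_{xxx}=0\quad (x>0),\qquad u(0,t)=g(t).
\end{equation}
For $c=1$ the function $h=-6u$ satisfies $h_t+h_x+hh_x+h_{xxx}=0$, the standard model for long waves in a channel with a wavemaker at one end. By a \emph{periodic solution} we mean a real smooth solution on $[0,\infty)\times\R$ which is $T$-periodic in $t$ and bounded together with each of its derivatives.

In experiments, a periodic wavemaker produces a periodic motion at every station of the channel \cite{BPS}. The first mathematical question raised by this observation is whether \eqref{kdv} has a periodic solution at all. It is also the existence part of the problem of the periodic Dirichlet-to-Neumann map, see \cite{BF,BL}.

Bona, Sun and Zhang \cite{BSZ03} obtained such a solution for small $g$, after adding a damping term to the equation. Without damping, the linearised problem is well understood \cite{SWY,MMH}, and the nonlinear one was analysed to second order in the amplitude by Bona and Lenells \cite{BL}. To the best of our knowledge, existence for large $g$ has remained open. We prove it, with no damping and no condition on $g$ or $T$, and we identify the wave that the boundary emits.

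\subsection{Finite-gap solutions and the radiation condition}

The KdV equation in \eqref{kdv} is the compatibility condition of
\begin{equation}\label{lax}
-\psi_{xx}+u\psi=\lambda\psi,\qquad \psi_t=b\psi_x-u_x\psi,\qquad b=4\lambda+2u-c .
\end{equation}
Take $N\ge0$ and $E_0<E_1<\dots<E_{2N}$, and put
$$
\Sigma=[E_0,E_1]\cup[E_2,E_3]\cup\dots\cup[E_{2N},\infty),\qquad R(\lambda)=\prod_{j=0}^{2N}(\lambda-E_j).
$$
In the upper half-plane $\C_+$ we use the branch $\sqrt R=\prod\sqrt{\lambda-E_j}$, with principal square roots. For a bounded continuous real potential $V$ on $\R$, let $m_\pm(x,\lambda)$ be the logarithmic derivatives of the solutions of $-\psi''+V\psi=\lambda\psi$ that are square integrable at $\pm\infty$. Denote by $\cT(\Sigma)$ the set of those $V$ whose spectrum is $\Sigma$ and for which $m_+=\overline{m_-}$ almost everywhere on $\Sigma+i0$. The following is classical, see \cite{DMN,SY}.

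\begin{Fact}\label{fact:torus}
In the topology of locally uniform convergence, $\cT(\Sigma)$ is an $N$-dimensional torus of smooth quasi-periodic functions. For each $V\in\cT(\Sigma)$ there are $\mu_j(x)\in[E_{2j-1},E_{2j}]$, $j=1,\dots,N$, such that
\begin{equation}\label{fg}
V=E_0+\sum_{j=1}^N(E_{2j-1}+E_{2j}-2\mu_j),\qquad m_\pm=\frac{\frac12W_x\pm i\sqrt R}{W},\qquad W=\prod_{j=1}^N(\lambda-\mu_j).
\end{equation}
In particular, $V\le E_{2N}$.
\end{Fact}

A \emph{finite-gap solution} is a solution of KdV on $\R^2$ which belongs to $\cT(\Sigma)$ at every time. Suppose that it is $T$-periodic in $t$. For $\lambda\notin\Sigma$, the solution of \eqref{lax} decaying as $x\to+\infty$ then satisfies
\begin{equation}\label{mult}
\psi(x,t+T)=\rho(\lambda)\psi(x,t).
\end{equation}
We call $\rho$ the \emph{multiplier}, and we call the finite-gap solution \emph{outgoing} if
\begin{equation}\label{out}
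|\rho(\lambda)|>1\quad\text{for all }\lambda\in\R\setminus\Sigma .
\end{equation}

To see the meaning of \eqref{out}, let $\varkappa(\lambda)>0$ be the exponential decay rate of $\psi$ in $x$. The envelope of $\psi$ moves with velocity $\log|\rho|/(T\varkappa)$. The limits of this velocity at the points $E_j$ are the $2N+1$ characteristic speeds of the Whitham equations \cite{FFM}, that is, the nonlinear group velocities of the wave. Under \eqref{out} none of them is negative.

\subsection{The existence theorem}

\begin{Theorem}\label{main}
For every $c\in\R$, every $T>0$ and every smooth $T$-periodic $g$, problem \eqref{kdv} has a periodic solution $u$ with the following property. There is an outgoing $T$-periodic finite-gap solution $u_\infty$ such that
\begin{equation}\label{conv}
\lim_{x\to\infty}\ \sup_{t\in\R}\ \bigl|\partial_x^j\partial_t^l(u-u_\infty)(x,t)\bigr|=0\qquad\text{for all }j,l\ge0 .
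\end{equation}
The spectrum of $u_\infty$ contains the half-line $[\Lambda,\infty)$, where
\begin{equation}\label{Lambda}
\Lambda=\tfrac18\,(c+2\max g).
\end{equation}
\end{Theorem}

\begin{Ex}[Constant boundary data]\label{ex}
The constant $E_0$ is a finite-gap solution with $N=0$ and $\rho=\exp\bigl(iT(4\lambda+2E_0-c)\sqrt{\lambda-E_0}\bigr)$. It is outgoing exactly when the long wave speed $c-6E_0$ is non-negative. Let $c=0$ and let $g$ be constant. For $g\le0$ the conclusion of Theorem \ref{main} holds with $u=u_\infty=g$. For $g>0$ the constant $g$ is not outgoing, and the conclusion holds with $u=2\bigl(x+\sqrt{2/g}\,\bigr)^{-2}$ and $u_\infty=0$.
\end{Ex}

\begin{Remark}\label{shift}
The substitution $(u,g,\lambda,c)\mapsto(u+s,\,g+s,\,\lambda+s,\,c+6s)$ preserves \eqref{kdv} and \eqref{lax} and replaces $\Lambda$ by $\Lambda+s$. Hence all values of $c$ are equivalent in Theorem \ref{main}.
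\end{Remark}

\subsection{Plan of the proof}

A periodic solution that radiates has infinite energy, so we do not look for it directly as a fixed point of the period map. We compose the period map with a small dilation. The dilation dissipates energy, and it only rescales the spectral parameter in \eqref{lax}. The composition has a fixed point, and the Weyl function of this fixed point continues analytically into the half-plane $\Re\lambda>\Lambda$. The continuation gives bounds for all derivatives, and these allow us to remove the dilation (Theorem \ref{t1}).

The same continuation closes all spectral gaps above $\Lambda$. The spectral curve of the monodromy in $t$ therefore has finite genus, and its Abel map singles out $u_\infty$ (Theorem \ref{t2}).

\section{Ingredients of the proof and two intermediate theorems}

All potentials $U$ on $[0,\infty)$ in this paper are real and satisfy $\sup_a\int_a^{a+1}|U|<\infty$. For $\lambda\notin\R$, the equation $-\psi''+U\psi=\lambda\psi$ then has a square integrable solution, unique up to a factor. The \emph{Weyl function} $m_U(x,\lambda)=\psi'(x)/\psi(x)$ maps $\C_+$ holomorphically into $\C_+$. We write $m_U(\lambda)=m_U(0,\lambda)$. If $U_j\to U$ in $L^1_{\rm loc}[0,\infty)$, then $m_{U_j}\to m_U$ locally uniformly in $\C_+$, by the usual argument with Weyl discs.

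The first ingredient is a monotonicity formula. System \eqref{lax} gives
\begin{equation}\label{laxt}
\psi_{xt}=\bigl(b(u-\lambda)-u_{xx}\bigr)\psi+u_x\psi_x ,
\end{equation}
and a direct computation shows that $j=\Im(\bar\psi\psi_x)$ satisfies
\begin{equation}\label{mono}
j_x=-\Im\lambda\,|\psi|^2,\qquad j_t=-\Im\lambda\,\Bigl(4|\psi_x|^2+(8\Re\lambda-2u-c)|\psi|^2\Bigr).
\end{equation}
The derivatives of $u$ do not appear here. At $x=0$ the last bracket is positive definite for $\lambda$ in the half-plane
$$
\Pi=\{\Re\lambda>\Lambda\}.
$$
We write $\Pi_\pm=\Pi\cap\{\pm\Im\lambda>0\}$, and we define $\cK$ as the class of potentials $U$ such that \emph{$m_U$ extends from $\C_+$ to a holomorphic map $\C_+\cup\Pi\to\C_+$}. By the first formula in \eqref{mono}, $m_U(x,\cdot)$ then has the same property for each $x\ge0$. By Montel's theorem and the open mapping theorem, $\cK$ is closed under convergence in $L^1_{\rm loc}[0,\infty)$, and the extended Weyl functions converge locally uniformly in $\Pi$.

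The second ingredient is the monodromy of a periodic solution $u$. Let $M(x,t,\lambda)$ be the matrix that sends $(\psi,\psi_x)(x,t)$ to $(\psi,\psi_x)(x,t+T)$. It is entire in $\lambda$, real for real $\lambda$, and has determinant $1$. Its half-trace $\Delta(\lambda)$ does not depend on $(x,t)$. The coefficients of the $t$-equations are bounded uniformly in $x$, so a solution of \eqref{lax} that is square integrable at one time is square integrable at all times. Thus $(1,m)$, where $m=m_{u(\cdot,t)}(x,\lambda)$, is an eigenvector of $M$, and \eqref{mult} holds with
\begin{equation}\label{rho}
\rho=M_{11}+M_{12}m,\qquad \rho+\rho^{-1}=2\Delta .
\end{equation}
This multiplier is holomorphic outside $[\inf u,\infty)$. By the second relation it extends continuously from $\C_+$ to $\R$, and for real $\lambda$ we always mean this extension. If $u(\cdot,t)\in\cK$ and $\lambda>\Lambda$, then the real matrix $M$ has the non-real eigenvector $(1,m)$, so $|\rho(\lambda)|=1$.

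The third ingredient is the energy identity. If $\zeta(x,t)$ is smooth and $v=u-\zeta$, then
\begin{equation}\label{energy}
\begin{gathered}
(v^2)_t+\bigl((c-6\zeta)v^2-4v^3+2vv_{xx}-v_x^2\bigr)_x=6\zeta_xv^2-2fv,\\
f=\zeta_t+c\zeta_x-6\zeta\zeta_x+\zeta_{xxx}.
\end{gathered}
\end{equation}
Let $\langle\cdot\rangle$ be the mean over a period in $t$. Taking $\zeta=0$, we see that the \emph{energy flux} $J=\langle cu^2-4u^3+2uu_{xx}-u_x^2\rangle$ of a periodic solution does not depend on $x$.

\begin{Theorem}\label{t1}
Let $c>0$ and $\Lambda>0$. Then \eqref{kdv} has a periodic solution $u$ such that
\begin{itemize}
\item[\rm(a)] $u(\cdot,t)\in\cK$ for all $t$;
\item[\rm(b)] $J\ge0$;
\item[\rm(c)] $\displaystyle\int_{\lambda_1}^\infty\log|\rho(\lambda)|\,\frac{d\lambda}{\lambda}\ge0$ for every $\lambda_1>0$.
\end{itemize}
\end{Theorem}

\begin{Theorem}\label{t2}
Let $u$ be a periodic solution with $u(\cdot,t)\in\cK$ for all $t$.
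\begin{itemize}
\item[\rm(i)] There is a $T$-periodic finite-gap solution $u_\infty$ for which \eqref{conv} holds. It has the same multiplier as $u$, with $|\rho|=1$ on $\Sigma$, and $E_{2N}\le\Lambda$.
\item[\rm(ii)] Either $u_\infty$ is outgoing, or $|\rho|<1$ on some interval $(\lambda_1,E_{2N})$.
\end{itemize}
\end{Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By Remark \ref{shift} we may take $c=0$. Put $A=\max|g|+1$ and let $L>A$. Apply Theorems \ref{t1} and \ref{t2} to the problem with drift $6L$ and datum $g+L$, and shift back by $L$. We obtain $u$ and $u_\infty$ with all the required properties except possibly \eqref{out}. If $E_{2N}>-L$, then (c) rules out the second alternative in (ii). So it suffices to prove that $E_{2N}>-L$ when $L$ is large.

Let $J_s$ be the energy flux of $u+s$, which solves KdV with drift $6s$. Expanding, we get
$$
J_s=J_0+2sI+2s^3,\qquad I=\langle u_{xx}-3u^2\rangle ,
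$$
and $I$ does not depend on $x$. By (b), $J_L\ge0$. Now use \eqref{energy} with $\zeta=(g+A)e^{-x}-A$. Here $v(0,t)=0$, $\zeta_x\le-e^{-x}$ and $f=O(e^{-x})$. Hence
$$
J_A+\langle v_x(0,\cdot)^2\rangle=\int_0^\infty\langle6\zeta_xv^2-2fv\rangle\,dx\le C,
$$
where $C$ depends only on $g$. The inequality $J_L-J_A\ge-C$ reads
$$
-I\le L^2+LA+A^2+\frac{C}{2(L-A)} ,
$$
and the right hand side is less than $3L^2$ for large $L$. On the other hand, if $E_{2N}\le-L$, then $u_\infty\le-L$ by Fact \ref{fact:torus}. Averaging $I$ over long $x$-intervals then gives $-I\ge3L^2$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{t1}}

\subsection{Fixed points of the dilated period map}

In this section $\|\cdot\|$ is the norm of $L^2=L^2(0,\infty)$. We use the well-posedness theorem of Faminskii \cite{Fam}, see also \cite{BSZ08}.

\begin{Fact}\label{fact:wp}
For any initial time and any initial datum $U\in L^2$, problem \eqref{kdv} has a global forward solution, continuous in $t$ with values in $L^2$. It depends continuously on $U$, uniformly on bounded time intervals. If $U\in H^6$ satisfies the two compatibility conditions at the corner, then it is the unique solution that is continuous with values in $H^6$.
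\end{Fact}

We call the latter solutions \emph{classical}. Their initial data are dense in $L^2$, and also in the weighted space used below. We derive all estimates for classical solutions. They pass to the general case by continuity and weak lower semicontinuity.

Let $\cS_t$ be the solution map from time $0$ to time $t$. For $\eps>0$ put
$$
(\cD_\eps U)(x)=e^{-2\eps}U(e^{-\eps}x),\qquad \cP=\cD_\eps\circ\cS_T .
$$
Note that $\|\cD_\eps U\|^2=e^{-3\eps}\|U\|^2$. Until the end of this subsection, $C$ denotes constants that depend only on $c$, $T$ and $g$.

\begin{Proposition}\label{p1}
For all small $\eps>0$ the map $\cP$ has a fixed point $U_\eps\in L^1\cap L^2$. The solution $u_\eps(\cdot,t)=\cS_tU_\eps$ satisfies
\begin{equation}\label{local}
\sup_{0\le t\le T}\int_a^{a+1}u_\eps^2\,dx+\int_0^T\!\!\int_a^{a+1}(\partial_xu_\eps)^2\,dx\,dt\le C\qquad\text{for }0\le a\le\eps^{-1/2}.
\end{equation}
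\end{Proposition}

\begin{proof}
\emph{Step 1: the basic inequality.} Let $0\le a\le\eps^{-1/2}$ and $A=\max|g|+1$. Put $\eta_a(x)=1/\cosh(x-a)$, $\eta=\eta_0+\eta_a$, and
$$
\zeta(x,t)=e^{-\delta x}\Bigl(g(t)e^{-x}-\int_0^x(A\eta_0+\eta_a)\Bigr),\qquad \delta=\frac{\eps}{14BT},
$$
where $B=A+\pi(A+1)$ is a bound for the bracket. Since $e^{-x}\le\eta_0$, we have
$$
\zeta(0,t)=g(t),\qquad \zeta_x\le-e^{-\delta x}\eta+\delta B,\qquad |f|\le Ce^{-\delta x}(\eta+\delta).
$$
For $v=u-\zeta$ and a smooth weight $\phi(x)$, bounded with its derivatives, \eqref{energy} gives
\begin{multline}\label{weighted}
\frac{d}{dt}\int\phi v^2+\phi(0)v_x(0,t)^2+3\int\phi'v_x^2\\
=\int\bigl(\phi'''+(c-6\zeta)\phi'+6\phi\zeta_x\bigr)v^2-4\int\phi'v^3-2\int\phi fv .
\end{multline}
Take $\phi=1$. We have $2|\int fv|\le\int(e^{-\delta x}\eta+\delta B)v^2+C$ and $7\delta BT=\eps/2$. Hence for $t\le T$
\begin{equation}\label{basic}
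\|v(t)\|^2+\int_0^t\Bigl(v_x(0,s)^2+5\int e^{-\delta x}\eta v^2\,dx\Bigr)ds\le e^{\eps/2}\|v(0)\|^2+C .
\end{equation}

Let $\zeta_0=\zeta(\cdot,0)=\zeta(\cdot,T)$ and $U=u(\cdot,0)$. Then $\cP U-\zeta_0=\cD_\eps v(T)+r$, where $r=\cD_\eps\zeta_0-\zeta_0$ satisfies
$$
\|r\|\le\eps\|2\zeta_0+x\zeta_0'\|\le C\eps(\delta^{-1/2}+1+a)\le C\eps^{1/2}.
$$
Therefore $\|\cP U-\zeta_0\|^2\le(1+\eps)e^{-3\eps}\|v(T)\|^2+(1+\eps^{-1})\|r\|^2\le e^{-2\eps}\|v(T)\|^2+C$. Together with \eqref{basic}, this gives
\begin{equation}\label{contract}
\|\cP U-\zeta_0\|^2+\int_0^T\!\!\int e^{-\delta x}\eta v^2\le e^{-\eps}\|U-\zeta_0\|^2+C .
\end{equation}

\emph{Step 2: existence.} Fix $\eps$ and take $a=0$. By \eqref{contract}, a large ball $\|U-\zeta_0\|\le R_0$ is mapped into itself. Let $U$ lie in this ball, so that $\|v(t)\|\le C_\eps$. In \eqref{weighted} take $\phi=(1+x)^2/(1+\nu x)^2$ with $0<\nu<1$. Then $0\le\phi'\le2\sqrt\phi$, and $\phi''$, $\phi'''$ are bounded uniformly in $\nu$. With $Y=\int\phi v^2$ and $Z=\int\phi'v_x^2$ we have $\int\phi'v^2\le C_\eps Y^{1/2}$ and
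$$
\int\phi'|v|^3\le\|\sqrt{\phi'}\,v\|_\infty\int\sqrt{\phi'}\,v^2\le C_\eps\bigl(1+Y^{1/8}Z^{1/4}\bigr)Y^{1/4}\le\tfrac14Z+C_\eps(1+Y^{1/2}).
$$
It follows that $Y'+Z\le6\delta BY+C_\eps(1+Y^{1/2})\le7\delta BY+C_\eps$. Let $\nu\to0$ and write $\|v\|_*=\|(1+x)v\|$. We obtain
\begin{equation}\label{star}
\|v(t)\|_*^2+\int_0^t\|v_x\|^2\,ds\le e^{\eps/2}\|v(0)\|_*^2+C_\eps\qquad(t\le T).
\end{equation}
Since $\|\cD_\eps v\|_*\le e^{-\eps/2}\|v\|_*$, this gives $\|\cP U-\zeta_0\|_*\le e^{-\eps/4}\|U-\zeta_0\|_*+C_\eps$. So for large $R_1$ the closed convex set
$$
\mathcal B=\{U:\ \|U-\zeta_0\|\le R_0,\ \|U-\zeta_0\|_*\le R_1\}\subset L^1\cap L^2
$$
is mapped into itself.

By \eqref{star}, the equation and the Aubin--Lions lemma, the solutions starting in $\mathcal B$ form a precompact subset of $L^2((0,\infty)\times(0,T))$. Any sequence of them therefore has a subsequence that converges in $L^2$ at some time $t_0<T$, and then also at time $T$ by Fact \ref{fact:wp}. Thus $\cP(\mathcal B)$ is precompact, and Schauder's theorem gives a fixed point $U_\eps$.

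\emph{Step 3: uniform bounds.} Let $u=u_\eps$, and let $a\le\eps^{-1/2}$ be arbitrary again. For small $\eps$ we have $\eta\le2e^{-\delta x}\eta+C\delta$. Hence \eqref{contract} and \eqref{basic} give
\begin{equation}\label{avg}
\eps\sup_{t\le T}\|v(t)\|^2+\int_0^T\!\!\int\eta v^2\le C,\qquad \|v(0)-\cD_\eps v(T)\|\le C\eps^{1/2}.
\end{equation}
These inequalities remain true for classical solutions sufficiently close to $u_\eps$, so we may assume that $u$ is classical. Put $\xi=\eta_a^3$ and
$$
Q=\sup_{t\le T}\int\xi v^2,\qquad D=\int_0^T\!\!\int\xi(v_x^2+v^2),\qquad G=\int_0^T\!\!\int\xi|v|^3 .
$$
At each time,
$$
\|\sqrt\xi\,v\|_\infty^4\le CQ\int\xi(v_x^2+v^2),\qquad \int\sqrt\xi\,v^2\le Q^{1/4}\Bigl(\int\eta_av^2\Bigr)^{3/4}.
$$
H\"older's inequality in $t$ and \eqref{avg} then give
\begin{equation}\label{cubic}
G\le CQ^{1/2}D^{1/4}.
\end{equation}

For $x\le y\le e^\eps x$ we have $\xi(y)\le C\xi(x)$ and $y\xi(y)\le a\xi(y)+C$. So the bounded weight $\phi=\int_0^x\xi$ satisfies $\phi(e^\eps x)-\phi(x)\le C\eps(a\xi(x)+1)$, and \eqref{avg} gives
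$$
\int\phi v(0)^2\le\int\phi(e^\eps x)v(T)^2+C\le\int\phi v(T)^2+C(1+\eps aQ).
$$
Integrate \eqref{weighted} with this weight over $[0,T]$. By \eqref{avg}, all terms on the right except the cubic one are bounded above by $C$. Hence
$$
D\le C(1+G+\eps aQ).
$$

Next take $\phi=\xi$ in \eqref{weighted}. It shows that $\int\xi v^2$ increases by at most $C(1+D+G)$ on any subinterval of $[0,T]$. By \eqref{avg}, this quantity is at most $C$ at some time, and $\int\xi v(0)^2\le C\int\xi v(T)^2+C$. Hence
$$
Q\le C(1+D+G).
$$
Since $\eps a\le\eps^{1/2}$ is small, the last two inequalities and \eqref{cubic} give $Q+D\le C+C(Q+D)^{3/4}$. This proves \eqref{local}.
\end{proof}

\subsection{The fixed points belong to $\cK$}

A matrix $X$ acts on the Riemann sphere by $X\cdot z=(X_{21}+X_{22}z)/(X_{11}+X_{12}z)$. Call $X(\lambda)$ \emph{admissible} if it is entire, real for real $\lambda$, has determinant $1$, and maps $\C_+$ into $\C_+$ for all $\lambda\in\Pi_-$.

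\begin{Lemma}\label{moebius}
For $U\in L^2$ and $0\le t\le T$ there is an admissible $X$ such that $m_{\cS_tU}(\lambda)=X(\lambda)\cdot m_U(\lambda)$ on $\C_+$. In particular, $\cS_t$ preserves $\cK\cap L^2$.
\end{Lemma}

\begin{proof}
For a classical solution, let $X$ be the matrix that sends $(\psi,\psi_x)(0,0)$ to $(\psi,\psi_x)(0,t)$. It transports the Weyl function because the $t$-equations preserve square integrability. It is admissible by the second formula in \eqref{mono}.

By approximation and Montel's theorem, it remains to bound $X$ locally uniformly in $\lambda$ in terms of $\|U\|$. The trace $u_x(0,\cdot)$ is bounded in $L^2(0,T)$ by \eqref{basic}. The function $p(t)=\int_0^tu_{xx}(0,s)\,ds$ is bounded as well, because for a cut-off $\chi$ equal to $1$ near $0$
$$
u_{xx}(0,t)=\frac d{dt}\int\chi u-cg+3g^2-\int\bigl(\chi'(cu-3u^2)+\chi'''u\bigr).
$$
By \eqref{laxt}, the system satisfied by $(\psi,\psi_x+p\psi)$ at $x=0$ does not contain $u_{xx}$. Its coefficients are bounded in $L^1(0,T)$, and Gronwall's inequality applies.
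\end{proof}

\begin{Proposition}\label{p2}
We have $u_\eps(\cdot,t)\in\cK$ for $0\le t\le T$.
\end{Proposition}

\begin{proof}
By Lemma \ref{moebius} it suffices to treat $t=0$. Let $m=m_{U_\eps}$. As $U_\eps\in L^1$, the Jost solution shows that $m$ extends continuously to $(0,\infty)$, with $\Im m>0$ there and $m(\lambda)/\sqrt\lambda\to i$ as $\lambda\to+\infty$.

For any potential $V$ we have $m_{\cD_\eps V}(\lambda)=e^{-\eps}m_V(e^{2\eps}\lambda)$. Also $e^{2\eps}\Pi_-\subset\Pi_-$, since $\Lambda>0$. So the identity $U_\eps=\cP^nU_\eps$ and Lemma \ref{moebius} give admissible matrices $X_n$ with
$$
m(\lambda)=X_n(\lambda)\cdot z_n(\lambda),\qquad z_n(\lambda)=e^{-n\eps}m(e^{2n\eps}\lambda).
$$
The function $\hat m_n(\lambda)=X_n(\lambda)\cdot i\sqrt\lambda$ is holomorphic on $\Pi_-$, continuous up to $(\Lambda,\infty)$, and takes values in $\C_+$. For real $\lambda>\Lambda$ we have $z_n(\lambda)\to i\sqrt\lambda$, and $X_n(\lambda)$ is an isometry of the hyperbolic plane $\C_+$. Hence $\hat m_n(\lambda)\to m(\lambda)$ for such $\lambda$.

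Define $\Phi_n=(m-i)/(m+i)$ on $\Pi_+$ and $\Phi_n=(\hat m_n-i)/(\hat m_n+i)$ on $\Pi_-$. Then $|\Phi_n|\le1$, and the jump of $\Phi_n$ across the real axis tends to zero pointwise. By dominated convergence, $\bar\partial\Phi_n\to0$ in the sense of distributions. Any weak-$*$ limit $\Phi$ is therefore holomorphic in $\Pi$, and $|\Phi|<1$ by the maximum principle. The function $i(1+\Phi)/(1-\Phi)$ is the required extension of $m$.
\end{proof}

\subsection{Potentials of class $\cK$ are smooth}

\begin{Lemma}\label{smooth}
Let $U\in\cK$, $a\ge0$, $\int_a^{a+1}|U|\le K$ and $0<d<1/2$. Then $U$ is smooth on $[a+d,a+1-d]$, and on this interval
$$
|U^{(l)}(x)|\le C_l\quad(l\ge0),\qquad |m_U(x,k^2)-ik|\le C\quad\bigl(|\arg k|\le\tfrac\pi8,\ |k|\ge C\bigr).
$$
The constants depend only on $K$, $d$ and $\Lambda$.
\end{Lemma}

\begin{proof}
For $|k|\ge k_0$, with $k_0$ large, we define a solution $n(x,k)$ of the Riccati equation
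\begin{equation}\label{ric}
n_x+n^2=U-k^2
\end{equation}
which is holomorphic in $k$ in each of four sectors. In the sector $S=\{|\arg k|\le\pi/8\}$ we have $k^2\in\Pi$, and we take $n=m_U(x,k^2)$. In $-S$ we take $n(x,k)=\overline{n(x,-\bar k)}$. In the upper and the lower of the two remaining sectors, we take the solutions that equal $ik$ at $x_0=a+1$ and at $x_0=a$ respectively. They are found from
\begin{equation}\label{volterra}
n(x)-ik=\int_{x_0}^xe^{2ik(y-x)}\bigl(U(y)-(n(y)-ik)^2\bigr)\,dy .
\end{equation}
The kernel has modulus $e^{-2|\Im k||y-x|}$, so \eqref{volterra} is a contraction for large $k_0$. It shows that in these two sectors $n-ik$ is bounded and tends to $0$ as $k\to\infty$.

From now on $x\in[a+d,a+1-d]$. We claim that the jumps of $n$ on the four separating rays are $O(e^{-\gamma|k|})$ for some $\gamma>0$. On the ray $\arg k=\pi/8$ both solutions have positive imaginary part at $a+1$. Their values at $x$ therefore lie in the same Weyl disc, whose diameter is
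$$
\Bigl(|\Im k^2|\int_x^{a+1}|s(y)|^2dy\Bigr)^{-1}.
$$
Here $s$ solves $-s''+Us=k^2s$ with $s(x)=0$ and $s'(x)=1$. Since $s(y)=k^{-1}\sin k(y-x)+O(|k|^{-2}e^{|\Im k||y-x|})$, the diameter is exponentially small. On the ray $\arg k=-\pi/8$ both solutions have positive imaginary part at $a$, because $U\in\cK$, and the same argument applies on $[a,x]$. The other two rays follow by symmetry.

In $S$ we have $|n+ik|\ge\Re k$, so $\tau=(n-ik)/(n+ik)$ is bounded and holomorphic. On the two boundary rays of $S$, the function $k\tau$ is bounded and tends to $0$. By the Phragm\'en--Lindel\"of theorem the same holds throughout $S$. Since $n-ik=2ik\tau/(1-\tau)$, after increasing $k_0$ we find that $n-ik$ is uniformly bounded and, for each $x$, tends to $0$ as $k\to\infty$ uniformly in $\arg k$. This proves the second estimate of the lemma.

Equation \eqref{ric} can be written as $2ik(n-ik)=U-n_x-(n-ik)^2$. Hence $2ik(n-ik)\to U$ as distributions in $x$, uniformly in $\arg k$. Integrating $n-ik$ over a large circle and applying Cauchy's theorem in each sector, we obtain for almost every $x$
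\begin{equation}\label{trace}
\pi U(x)=\oint_{|k|=k_0}n(x,k)\,dk+\sum_{\text{four rays}}\int\bigl(n_1(x,k)-n_2(x,k)\bigr)\,dk ,
\end{equation}
where $n_1,n_2$ are the two boundary values on a ray, in the appropriate order. Thus $U$ is continuous and bounded.

Suppose that $U$ is bounded in $C^l$. By \eqref{ric}, the derivatives of $n$ of order at most $l+1$ grow at most polynomially in $k$. Since $(n_1-n_2)_x=-(n_1+n_2)(n_1-n_2)$, the same derivatives of $n_1-n_2$ decay exponentially. So \eqref{trace} bounds $U$ in $C^{l+1}$, and the lemma follows by induction.
\end{proof}

\subsection{End of the proof of Theorem \ref{t1}}

\emph{Passing to the limit.} By \eqref{local}, Proposition \ref{p2}, Lemma \ref{smooth} and the equation, each derivative of $u_\eps$ is bounded on $[d,\eps^{-1/2}]\times[0,T]$ uniformly in $\eps$, for every $d>0$. Along a sequence $\eps\to0$, the solutions $u_\eps$ converge with all derivatives, locally uniformly for $x>0$, to a solution $u$. The relation $u_\eps(x,0)=e^{-2\eps}u_\eps(e^{-\eps}x,T)$ becomes $u(x,0)=u(x,T)$. So $u$ extends to a smooth $T$-periodic solution for $x>0$, with all derivatives bounded for $x\ge d$.

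By \eqref{local} with $a=0$, near the boundary $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$, and the trace of $u$ is $g$. Moreover, $u_\eps(\cdot,t)\to u(\cdot,t)$ in $L^1_{\rm loc}[0,\infty)$ for each $t$. This proves (a).

\emph{Smoothness at the boundary.} Let $\chi$ be a cut-off supported in $[0,1)$ and equal to $1$ near $0$. Then $v=\chi u$ satisfies $v_t+v_{xxx}=F_x$, where $F$ vanishes for $x\ge1$ and differs from $\chi(3u^2-cu)$ by a smooth function. Expand in Fourier series in $t$. For $l\ne0$, let $z_0,z_1,z_2$ be the roots of $z^3=-2\pi il/T$, numbered so that $\Re z_0=0$, $\Re z_1>0$ and $\Re z_2<0$. The function
$$
p_l(x)=\frac1{3z_2}\int_0^xe^{z_2(x-y)}F_l(y)\,dy-\sum_{j=0,1}\frac1{3z_j}\int_x^\infty e^{z_j(x-y)}F_l(y)\,dy
$$
solves the same ordinary differential equation as $v_l$, and both tend to $0$ at infinity. Hence $v_l=p_l+(g_l-p_l(0))e^{z_2x}$, and
$$
\sup_x|v_l|\le|g_l|+C|l|^{-1/3}\|F_l\| .
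$$
So on $0<x<1$, if $u$ and $u^2$ lie in $L^2_xH^\sigma_t$, then $u\in L^\infty_xH^{\sigma+1/3}_t$.

We may start with $\sigma=0$, because $L^\infty_tL^2_x\cap L^2_tH^1_x\subset L^4$. The product rules $H^{1/3}\cdot H^{1/3}\subset H^{1/6}$ and $H^{1/2}\cdot H^{1/2}\subset H^{1/3}$ lead to $u\in L^\infty_xH^{2/3}_t$. From there on the Sobolev spaces are algebras and the iteration continues indefinitely. Thus all $t$-derivatives of $u$ are bounded. Integrating the equation from $x$ to $1$ then bounds the $x$-derivatives one after another. So $u$ is a periodic solution.

\emph{Proof of} (b). Let $\phi$ be smooth and non-decreasing, with $\phi=0$ on $[0,1]$ and $\phi=1$ on $[2,\infty)$. By \eqref{local},
$$
\int\phi\,u_\eps(\cdot,0)^2\le\int\phi(e^\eps x)\,u_\eps(x,T)^2dx\le\int\phi\,u_\eps(\cdot,T)^2+C\eps .
$$
For fixed $\eps$, Lemma \ref{smooth} bounds all derivatives of $u_\eps$ on $x\ge1$. They tend to $0$ at infinity because $u_\eps(\cdot,t)\in L^2$. So we may integrate \eqref{energy}, with $\zeta=0$, against $\phi$ and get
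$$
\int_0^T\!\!\int\phi'\bigl(cu_\eps^2-4u_\eps^3+2u_\eps\partial_x^2u_\eps-(\partial_xu_\eps)^2\bigr)\ge-C\eps .
$$
In the limit this is $J\ge0$.

\emph{Proof of} (c). Let $X^\eps(\lambda)$ be the transfer matrix of \eqref{lax} for $u_\eps$ along the path with vertices $(x,t)=(0,0),(1,0),(1,T),(0,T)$. It is entire, real for real $\lambda$ and unimodular, and it converges locally uniformly to $M(0,0,\lambda)$. It carries $m_\eps=m_{U_\eps}$ to the Weyl function of $u_\eps(\cdot,T)$, which is $\tilde m_\eps(\lambda)=e^\eps m_\eps(e^{-2\eps}\lambda)$. Put
$$
\rho_\eps=X^\eps_{11}+X^\eps_{12}m_\eps,\qquad\text{so that}\qquad \rho_\eps^{-1}=X^\eps_{22}-X^\eps_{12}\tilde m_\eps .
$$
The functions $m_\eps$ and $\tilde m_\eps$ converge in $\C_+$. By the Herglotz representation they are $O(1/\Im\lambda)$ on bounded sets, uniformly in $\eps$. So the harmonic functions $\log|\rho_\eps|$ converge to $\log|\rho|$ in $\C_+$, and on bounded sets they are dominated by $C+|\log\Im\lambda|$. By Green's formula, their boundary values on $(0,\infty)$ converge as distributions.

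For $\lambda>0$ put $q(\lambda)=\Im m_\eps(\lambda)/\sqrt\lambda$. As $X^\eps(\lambda)$ is real and unimodular,
$$
|\rho_\eps(\lambda)|^2=\frac{\Im m_\eps(\lambda)}{\Im\tilde m_\eps(\lambda)}=\frac{q(\lambda)}{q(e^{-2\eps}\lambda)} .
$$
Let $\vartheta\in C_c^\infty(0,\infty)$ be non-decreasing on $(0,\Lambda+1]$. Then
$$
2\int\vartheta\log|\rho_\eps|\,\frac{d\lambda}\lambda=\int\bigl(\vartheta(\lambda)-\vartheta(e^{2\eps}\lambda)\bigr)\log q(\lambda)\,\frac{d\lambda}\lambda .
$$
The bracket is $O(\eps)$. For $\lambda\le\Lambda+\frac12$ it is non-positive, while $\log q\le q$ and $q$ is locally bounded in $L^1$ uniformly in $\eps$, again by the Herglotz representation. For $\lambda\ge\Lambda+\frac12$ the function $\log q$ is locally bounded uniformly in $\eps$, because $m_\eps$ converges in $\Pi$. So the integral is at least $-C\eps$, and in the limit $\int\vartheta\log|\rho|\,d\lambda/\lambda\ge0$. Since $|\rho|=1$ on $(\Lambda,\infty)$, letting $\vartheta$ approach a step function gives (c). \qed

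\section{Proof of Theorem \ref{t2}}

\subsection{The spectral curve has finite genus}

Put $y=\rho-\Delta$, so that $y^2=\Delta^2-1$. For $\lambda\in\Pi_+$ and square integrable $\psi$, the positive quantity $j(0,t)$ is strictly decreasing by \eqref{mono}. Hence $|\rho|<1$ on $\Pi_+$, and $y\not\equiv0$.

The function $y$ is holomorphic outside $[\inf u,\infty)$. It is real on $(-\infty,\inf u)$ and purely imaginary on $(\Lambda,\infty)$. So the zeros of odd order of the entire function $\Delta^2-1$ all lie in $[\inf u,\Lambda]$, and their number is finite and odd. Call them $E_0<\dots<E_{2N}$, and define $\Sigma$ and $R$ as in the introduction. Then
\begin{equation}\label{curve}
y=i\,e(\lambda)\sqrt{R(\lambda)}
\end{equation}
with a real entire function $e$. In particular, $\rho$ is holomorphic outside $\Sigma$ and $|\rho|=1$ on $\Sigma$.

Fix $t$, and write $m(x,\lambda)=m_{u(\cdot,t)}(x,\lambda)$ and $w(x,\lambda)=M_{12}(x,t,\lambda)$. The function $w(x,\cdot)$ is not identically zero. Otherwise $M_{11}=\rho$ and $M_{22}=\rho^{-1}$, and $m=M_{21}/(M_{11}-M_{22})$ would be real on the real axis, which is impossible in $\cK$. So \eqref{rho} gives
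\begin{equation}\label{mform}
m=\frac{\rho-M_{11}}{w},\qquad \Im m(x,\lambda+i0)=\Bigl|\frac{y(\lambda)}{w(x,\lambda)}\Bigr|\quad\text{on }\Sigma .
\end{equation}
Thus $m$ is meromorphic outside $\Sigma$, and the essential spectrum of $u(\cdot,t)$ is contained in $\Sigma$. We also have
\begin{equation}\label{masym}
m(x,k^2)=ik+O(1)\qquad\bigl(k\to\infty,\ -\tfrac\pi8\le\arg k\le\tfrac{9\pi}8\bigr),
\end{equation}
uniformly in $x\ge1$ and $t$, where $m$ is continued from $\Im k>0$. Near the real axis this is Lemma \ref{smooth}. In the remaining sector it follows from \eqref{volterra} with $x_0=\infty$, since $u$ is bounded.

\begin{Lemma}\label{limits}
Let $x_n\to\infty$, and let $u(\cdot+x_n,\cdot)\to\tilde u$ locally uniformly on $\R^2$ with all derivatives. Then $\tilde u(\cdot,t)\in\cT(\Sigma)$, the multiplier of $\tilde u$ is $\rho$, and $\tilde w=\lim w(x_n,\cdot)$ is not identically zero.
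\end{Lemma}

\begin{proof}
The matrices $M(x_n,t,\cdot)$ converge to the monodromy matrix $\tilde M$ of $\tilde u$ at $(0,t)$. The vectors $(1,\tilde m_\pm)$ are independent eigenvectors of $\tilde M$, and $\tilde m_+=\lim m(x_n,\cdot)$. Hence $\tilde M_{11}+\tilde w\,\tilde m_\pm=\rho^{\pm1}$. It follows that $\tilde w\not\equiv0$, and that $\tilde m_+=\overline{\tilde m_-}\notin\R$ almost everywhere on $\Sigma$. In particular the spectrum of $\tilde u(\cdot,t)$ contains $\Sigma$. Translating compactly supported approximate eigenfunctions by $x_n$, we see that this spectrum lies in the essential spectrum of $u(\cdot,t)$. So it equals $\Sigma$.
\end{proof}

By the Arzel\`a--Ascoli theorem, the translates of $u(\cdot,t)$ therefore approach the torus $\cT(\Sigma)$. We now show that they follow a single orbit on it.

\subsection{The Abel map and the asymptotic phase}

For $l=1,\dots,N$, let $h_l$ be the bounded harmonic function on $\C\setminus\Sigma$ that equals $1$ on $\Sigma\cap(-\infty,E_{2l-1}]$ and $0$ on the rest of $\Sigma$. We use the real form of Jacobi's inversion theorem, see \cite{SY}.

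\begin{Fact}\label{fact:abel}
For $V\in\cT(\Sigma)$, put $\sigma_j=1$ if $\mu_j(0)$ lies in the open gap and is a pole of $m_+(0,\cdot)$, and $\sigma_j=-1$ otherwise. The map $V\mapsto\bigl(\frac12\sum_j\sigma_jh_l(\mu_j(0))\bigr)_{l=1}^N$ is a homeomorphism of $\cT(\Sigma)$ onto $\R^N/\Z^N$.
\end{Fact}

Let $\nu_l$ be the signed measure on $\Sigma$ whose density is $1/\pi$ times the upward normal derivative of $h_l$. This density is $O(|\lambda-E_j|^{-1/2})$ near $E_j$ and $O(\lambda^{-3/2})$ at infinity. For $x\ge1$ define $\cA(x)\in\R^N/\Z^N$ by
\begin{equation}\label{abel}
\cA_l(x)=\sum_ph_l(p)+\frac12\int_\Sigma\log\Im m(x,\lambda+i0)\,d\nu_l(\lambda),
\end{equation}
where $p$ runs over the poles of $m(x,\cdot)$ outside $\Sigma$. These poles are simple and lie in $[\inf u,\Lambda]$. By \eqref{mform} and \eqref{masym}, the sum is finite and the integral converges. For $V\in\cT(\Sigma)$, define $\cA[V]$ by the same formula with $m_+(0,\cdot)$ in place of $m(x,\cdot)$.

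\begin{Lemma}\label{linear}
The map $V\mapsto\cA[V]$ is a homeomorphism of $\cT(\Sigma)$ onto $\R^N/\Z^N$. There is $\omega\in\R^N$, depending only on $\Sigma$, such that
$$
\cA(x)=\cA(1)+(x-1)\omega,\qquad \cA[V(\cdot+x)]=\cA[V]+x\omega .
$$
\end{Lemma}

\begin{proof}
Let $F(\lambda)=\psi(x,\lambda)/\psi(1,\lambda)$, where $\psi$ is the square integrable solution. This function is meromorphic outside $\Sigma$ and satisfies $F(\bar\lambda)=\overline{F(\lambda)}$. By \eqref{mform} it continues meromorphically across both sides of $\Sigma$, in the variable $\sqrt{\lambda-E_j}$ at the end points. Its divisor outside $\Sigma$ consists of the poles of $m(x,\cdot)$ minus the poles of $m(1,\cdot)$. On $\Sigma$ we have $|F|^2=\Im m(1,\cdot)/\Im m(x,\cdot)$ by \eqref{mono}. At infinity, $\log F=i(x-1)k+O(1)$ by \eqref{masym}, while $h_l=\mathrm{const}\cdot\Im(1/k)+O(k^{-2})$.

Apply Green's formula to $h_l$ and $\log|F|$ in a large disc from which a thin neighbourhood of $\Sigma$ is removed. In the limit we get
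\begin{equation}\label{green}
\sum_{\text{zeros of }F}h_l-\sum_{\text{poles of }F}h_l=\int_\Sigma\log|F|\,d\nu_l+(x-1)\omega_l+n_l .
\end{equation}
The term $(x-1)\omega_l$ comes from the large circle. The integer $n_l$ is, up to sign, the winding number of $F$ around the bands on which $h_l=1$. This proves the first formula of the lemma. The second is proved in the same way, using \eqref{fg}.

Now apply the same computation to $F=\lambda-\mu$, with $\mu$ in an open gap. The last two terms of \eqref{green} are absent, so $h_l(\mu)=\int\log|\lambda-\mu|\,d\nu_l$. By continuity this holds on the closed gaps. Since $\Im m_+=\sqrt{|R|}/|W|$ on $\Sigma$, the map $\cA[V]$ differs by a constant from the map in Fact \ref{fact:abel}.
\end{proof}

\begin{proof}[Proof of {\rm(i)}]
Let $\mathcal Z$ be the finite set of zeros of $y$ in $[\inf u,\Lambda]$. Let $H\subset\R^N/\Z^N$ be the countable group generated by the vectors $(h_l(z))_{l=1}^N$, $z\in\mathcal Z$. In the situation of Lemma \ref{limits} put $V=\tilde u(\cdot,t)$. We claim that every limit point of $\cA(x_n)-\cA[V]$ lies in $H$.

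Since $w(x_n,\cdot)\to\tilde w\not\equiv0$ locally uniformly in $\C$, we have $\log|w(x_n,\cdot)|\to\log|\tilde w|$ in $L^p_{\rm loc}(\R)$ for all $p<\infty$. By \eqref{mform} and \eqref{masym}, the integrals in \eqref{abel} converge to those for $V$. The number of poles stays bounded, because the poles are zeros of $w(x_n,\cdot)$. Near a point outside $\Sigma$ where $y\ne0$, the eigenvalue $\rho$ of $M$ is simple, so the corresponding eigenvectors converge uniformly. By Hurwitz's theorem, the poles of $m(x_n,\cdot)$ near such a point converge to those of $\tilde m_+$, with the same count. All remaining poles of $m(x_n,\cdot)$ accumulate on $\mathcal Z$, and all remaining poles of $\tilde m_+$ lie in $\mathcal Z$. This proves the claim.

Extend $u(\cdot,t)$ to $x<0$ by a constant, and fix a metric for locally uniform convergence. For each $x\ge1$ choose a point $V_x\in\cT(\Sigma)$ closest to $u(\cdot+x,t)$. Their distance tends to $0$ as $x\to\infty$. By Lemma \ref{linear}, the oscillation of the function $\cA(x)-\cA[V_x]$ on unit intervals then tends to $0$. So the set of its limit points at infinity is compact and connected. By the claim it is countable, and hence it is a single point.

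It follows that $\cA[V_x]-x\omega$ converges. Let $u_\infty(\cdot,t)\in\cT(\Sigma)$ be the preimage of the limit. By Lemma \ref{linear}, $u(x,t)-u_\infty(x,t)\to0$ as $x\to\infty$, for each $t$.

Choose $x_n\to\infty$ with $x_n\omega\to0$ in $\R^N/\Z^N$. Then $u(\cdot+x_n,t)\to u_\infty(\cdot,t)$ for all $t$. Since all derivatives of $u$ are bounded, $u_\infty$ is a smooth $T$-periodic solution with bounded derivatives. By Lemma \ref{limits} its multiplier is $\rho$. Equicontinuity and interpolation turn the convergence for each $t$ into \eqref{conv}.
\end{proof}

\subsection{The sign of $\log|\rho|$ in the gaps}

\begin{proof}[Proof of {\rm(ii)}]
By \eqref{rho}, $\rho'/\rho=\Delta'/y$. Differentiating $\Delta^2-1=-Re^2$ shows that $\Delta'/e$ is entire. So by \eqref{curve}
$$
\frac{\rho'}{\rho}=6iT\,\frac{P(\lambda)}{\sqrt{R(\lambda)}}
$$
with a real entire function $P$. For large $|k|$, where $\lambda=k^2$, the multiplier is a holomorphic function of $k$ that is inverted by $k\mapsto-k$. From \eqref{lax} and \eqref{masym},
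$$
\rho=\exp\int_0^T(bm-u_x)\,dt=\exp\bigl(4iTk^3+O(k^2)\bigr).
$$
Hence $P$ is a monic polynomial of degree $N+1$.

Put $\gamma=\log|\rho|$ and $E_{-1}=-\infty$. On the gap $(E_{2j-1},E_{2j})$, $j=0,\dots,N$, we have
$$
\gamma'=6T(-1)^{N-j}\,P/\sqrt{|R|},
$$
and $\gamma$ vanishes at the finite end points. So $P$ has a zero in each of the $N$ bounded gaps. Let $\lambda_0\in\R$ be its remaining zero.

If $\lambda_0<E_{2N}$, then $\gamma'>0$, and hence $\gamma<0$, just to the left of $E_{2N}$. If $\lambda_0\ge E_{2N}$, then $\gamma'<0$ near the right end of every gap. In this case $\gamma'$ changes sign exactly once in each bounded gap and never in the unbounded one. So $\gamma>0$ on $\R\setminus\Sigma$, and $u_\infty$ is outgoing.
\end{proof}

\section{Conclusion and outlook}

We have shown that every smooth periodic Dirichlet datum for KdV has periodic Neumann values, and that the corresponding solution can be chosen to emit an outgoing wave with finitely many phases. We add some comments on earlier work and on the origin of the tools.

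\begin{itemize}
\item The picture of a periodic driver that emits outgoing multiphase waves is due to Deift, Kriecherbauer and Venakides \cite{DKV}, who constructed such solutions for lattices with a small periodic driver. A lattice has a bounded band of frequencies. For KdV every harmonic has a propagating mode, and infinitely many incoming modes have to be excluded. This is the role of the class $\cK$.

\item For KdV on a bounded interval, periodic solutions with small forcing were found by Usman and Zhang \cite{UZ}. The monodromy in $t$ is a standard tool for periodic boundary data, see Lenells and Fokas \cite{LF}. There it is used to test whether given periodic Dirichlet and Neumann values are compatible.

\item The comparison function in Proposition \ref{p1} is a background flow in the sense of Hopf, as in \cite{NST}, and the gain of a derivative there is Kato's local smoothing \cite{Kato}. The linear fractional evolution of Weyl functions in boundary value problems goes back to L.~Sakhnovich, see \cite{SSR}.

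\item The use of the hyperbolic metric in Proposition \ref{p2} follows Breimesser and Pearson \cite{BP} and Remling \cite{Rem}. Lemma \ref{smooth} is a local relative of the compactness theorem for reflectionless potentials \cite{Mar}, and \eqref{trace} is a contour version of the trace formula of Deift and Trubowitz \cite{DT}. Identifying an asymptotic orbit through right limits and the Abel map is a method from the Szeg\H o theory of finite-gap Jacobi matrices \cite{CSZ}.
\end{itemize}

Theorem \ref{main} is an existence theorem. We do not claim that the outgoing solution is unique, or that it attracts the solution starting from rest. It would be interesting to know for which $g$ these properties hold, and to determine $N$ and $\Sigma$ from $g$. Example \ref{ex} shows that the convergence in \eqref{conv} can be algebraic, and one may ask whether it is exponential whenever all the Whitham speeds of $u_\infty$ are positive.

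\begin{thebibliography}{99}

\bibitem{BF} J.\,L. Bona, A.\,S. Fokas, \emph{Initial-boundary-value problems for linear and integrable nonlinear dispersive partial differential equations}, Nonlinearity 21 (2008), T195--T203.

\bibitem{BL} J.\,L. Bona, J. Lenells, \emph{The KdV equation on the half-line: time-periodicity and mass transport}, arXiv:1906.05053.

\bibitem{BPS} J.\,L. Bona, W.\,G. Pritchard, L.\,R. Scott, \emph{An evaluation of a model equation for water waves}, Philos. Trans. Roy. Soc. London A 302 (1981), 457--510.

\bibitem{BSZ03} J.\,L. Bona, S.\,M. Sun, B.-Y. Zhang, \emph{Forced oscillations of a damped Korteweg--de Vries equation in a quarter plane}, Commun. Contemp. Math. 5 (2003), 369--400.

\bibitem{BSZ08} J.\,L. Bona, S.\,M. Sun, B.-Y. Zhang, \emph{Non-homogeneous boundary value problems for the Korteweg--de Vries and the Korteweg--de Vries--Burgers equations in a quarter plane}, Ann. Inst. H. Poincar\'e C 25 (2008), 1145--1185.

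\bibitem{BP} S.\,V. Breimesser, D.\,B. Pearson, \emph{Asymptotic value distribution for solutions of the Schr\"odinger equation}, Math. Phys. Anal. Geom. 3 (2000), 385--403.

\bibitem{CSZ} J.\,S. Christiansen, B. Simon, M. Zinchenko, \emph{Finite gap Jacobi matrices, II. The Szeg\H o class}, Constr. Approx. 33 (2011), 365--403.

\bibitem{DKV} P. Deift, T. Kriecherbauer, S. Venakides, \emph{Forced lattice vibrations, I, II}, Comm. Pure Appl. Math. 48 (1995), 1187--1298.

\bibitem{DT} P. Deift, E. Trubowitz, \emph{Inverse scattering on the line}, Comm. Pure Appl. Math. 32 (1979), 121--251.

\bibitem{DMN} B.\,A. Dubrovin, V.\,B. Matveev, S.\,P. Novikov, \emph{Non-linear equations of Korteweg--de Vries type, finite-zone linear operators, and Abelian varieties}, Russian Math. Surveys 31:1 (1976), 59--146.

\bibitem{Fam} A.\,V. Faminskii, \emph{An initial boundary-value problem in a half-strip for the Korteweg--de Vries equation in fractional-order Sobolev spaces}, Comm. Partial Differential Equations 29 (2004), 1653--1695.

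\bibitem{FFM} H. Flaschka, M.\,G. Forest, D.\,W. McLaughlin, \emph{Multiphase averaging and the inverse spectral solution of the Korteweg--de Vries equation}, Comm. Pure Appl. Math. 33 (1980), 739--784.

\bibitem{Kato} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Adv. Math. Suppl. Stud. 8, Academic Press, 1983, 93--128.

\bibitem{LF} J. Lenells, A.\,S. Fokas, \emph{The nonlinear Schr\"odinger equation with $t$-periodic data: I. Exact results}, arXiv:1412.0304.

\bibitem{MMH} Y. Mao, D. Mantzavinos, M.\,A. Hoefer, \emph{Long-time asymptotics and the radiation condition for linear evolution equations on the half-line with time-periodic boundary conditions}, arXiv:2307.14670.

\bibitem{Mar} V.\,A. Marchenko, \emph{The Cauchy problem for the KdV equation with non-decreasing initial data}, in: What is Integrability?, Springer, 1991, 273--318.

\bibitem{NST} B. Nicolaenko, B. Scheurer, R. Temam, \emph{Some global dynamical properties of the Kuramoto--Sivashinsky equations: nonlinear stability and attractors}, Physica D 16 (1985), 155--183.

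\bibitem{Rem} C. Remling, \emph{The absolutely continuous spectrum of one-dimensional Schr\"odinger operators}, Math. Phys. Anal. Geom. 10 (2007), 359--373.

\bibitem{SSR} A.\,L. Sakhnovich, L.\,A. Sakhnovich, I.\,Ya. Roitberg, \emph{Inverse Problems and Nonlinear Evolution Equations}, De Gruyter, 2013.

\bibitem{SWY} J. Shen, J. Wu, J.-M. Yuan, \emph{Eventual periodicity for the KdV equation on a half-line}, Physica D 227 (2007), 105--119.

\bibitem{SY} M. Sodin, P. Yuditskii, \emph{Almost periodic Sturm--Liouville operators with Cantor homogeneous spectrum}, Comment. Math. Helv. 70 (1995), 639--658.

\bibitem{UZ} M. Usman, B.-Y. Zhang, \emph{Forced oscillations of the Korteweg--de Vries equation on a bounded domain and their stability}, Discrete Contin. Dyn. Syst. 26 (2010), 1509--1523.

\end{thebibliography}

\end{document}
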